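\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gr}{\operatorname{Gr}_k(\C^n)}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\title{Dimers, real rational curves and a quantum Shapiro--Shapiro theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Quantum Kostka numbers count both dimer configurations on the cylinder and rational curves in the Grassmannian. We give an explicit family of special Schubert conditions for which, at all distinct real marked points, these curves are real, transverse and in canonical bijection with the dimer configurations. We also prove that a rational curve of any degree is real whenever its Wronskian at an $n$th root of unity has only real zeros, and that it is totally nonnegative if no zero is positive. The Shapiro--Shapiro theorem of Mukhin, Tarasov and Varchenko and the positivity theorem of Karp and Purbhoo are limits of the case of degree zero.
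\end{abstract}

\section{Rational curves and dimer configurations}

The quantum Kostka numbers of Bertram, Ciocan-Fontanine and Fulton \cite{BCF} count rational curves in the Grassmannian. Korff \cite{Korff} expressed them as numbers of honeycomb dimer configurations on the cylinder and of vertices in Kirillov--Reshetikhin crystals; see \cite{GKM} for recent work on the underlying lattice model. We lift this equality of numbers to a bijection with the curves themselves. The bijection rests on a reality theorem.

Fix $n\geq3$ and $0<k<n$, and set $\xi=e^{i\pi/n}$, $\zeta=\xi^2$. Let $\cA$ be the set of partitions $\rho=(\rho_1,\ldots,\rho_k)$ with $\rho_1-\rho_k\leq n-k$, and $\Pi_{k,n}$ the subset with $\rho_1\leq n-k$. Put
\[
p_j(\rho)=\rho_j+k-j,\qquad D_\rho=\prod_{a<b}\sin\frac{\pi(p_a(\rho)-p_b(\rho))}{n}>0\,.
\]
For $\nu\in\Pi_{k,n}$ define $\nu[d]$ by repeating $d$ times the following step: add $n$ to the smallest $p_j$ and reorder. Each element of $\cA$ arises exactly once in this way, and $|\nu[d]|=|\nu|+nd$.

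Identify $\C^n$ with the polynomials in $x$ of degree less than $n$, so that $\C[x]=\C^n\otimes\C[z]$ with $z=x^n$. Taking exterior products over $\C[z]$, the elements
\[
\bx_\rho=x^{p_1(\rho)}\wedge\cdots\wedge x^{p_k(\rho)},\qquad\rho\in\cA,
\]
form a $\C$-basis of $\bigwedge^k\C^n\otimes\C[z]$, because $\bx_{\nu[d]}=((-1)^{k-1}z)^d\,\bx_\nu$. They can be evaluated at $k$ points having the same $n$th power, by $\bx_\rho(x_1,\ldots,x_k)=\det(x_a^{p_b(\rho)})$.

A \emph{curve} is a morphism $\gamma:\mathbb{P}^1\to\Gr$, with coordinate $z$ on $\mathbb{P}^1$. Write its Pl\"ucker coordinates, which are coprime polynomials in $z$, as $\omega=\sum_\rho\omega_\rho\bx_\rho$. Its \emph{Wronskian} is
\begin{equation}\label{Wr}
\Wr_\omega(u)=\sum_{\rho\in\cA}D_\rho\,\omega_\rho\,u^{|\rho|}
=(2iu)^{-\binom k2}\,\omega(\xi^{k-1}u,\xi^{k-3}u,\ldots,\xi^{1-k}u)\,.
\end{equation}
The second equality is the Weyl denominator formula.

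For $\mu,\nu\in\Pi_{k,n}$ let $\Omega^\mu$ be the Schubert cell of subspaces whose nonzero elements vanish at $x=0$ to the orders $p_j(\mu)$. Let $\Omega_\nu$ be the opposite cell of subspaces whose nonzero elements have the degrees $p_j(\nu)$. Denote by $\cM=\cM(\mu,\nu,d)$ the space of curves of degree $d$ with $\gamma(0)\in\Omega^\mu$ and $\gamma(\infty)\in\Omega_\nu$. Every curve lies in exactly one such space. We shall see in Proposition \ref{prop:finite} that $\omega$ can be scaled so that
\[
\Wr_\omega(u)=u^{|\mu|}w_\gamma(u),\qquad w_\gamma\text{ monic of degree }N=nd+|\nu|-|\mu|,\quad w_\gamma(0)\neq0\,.
\]
We always use this scaling.

\begin{Thm}[Reality and positivity]\label{thm:real}
Let $\gamma\in\cM$ and suppose that all zeros of $w_\gamma$ are real. Multiple zeros are allowed.
\begin{enumerate}
\item[(i)] The curve is real: $\omega_\rho\in\mathbb{R}$ for all $\rho$.
\item[(ii)] If all zeros of $w_\gamma$ are negative, then $\omega_\rho\geq0$ for all $\rho$.
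\item[(iii)] The map $\cM\to\C^N$, $\gamma\mapsto w_\gamma$, is a local isomorphism at $\gamma$.
\end{enumerate}
\end{Thm}

We now impose special Schubert conditions. For $0<m<n$ and real $y\neq0$ let
\[
E_m(y)=\{f\in\C^n: f(\xi^{m-1}y)=f(\xi^{m-3}y)=\cdots=f(\xi^{1-m}y)=0\}\,.
\]
This is a real subspace of codimension $m$. The $k$-planes whose map to $\C^n/E_m(y)$ fails to have maximal rank form a special Schubert variety $X_m(y)$ of codimension $s=|m-k|+1$. Its class $\theta_m$ is the Chern class $h_s$ if $m\geq k$, and the Chern class $e_s$ if $m\leq k$.

Fix $m_1,\ldots,m_r$ with codimensions $s_1+\cdots+s_r=N$. Let $K$ be the coefficient of $q^d\sigma_\nu$ in the quantum product $\sigma_\mu*\theta_{m_1}*\cdots*\theta_{m_r}$. By the quantum Pieri rule \cite{Bertram,BCF,Postnikov}, $K$ is the size of the set $\Gamma$ of chains
\[
\mu=\rho^0\subset\rho^1\subset\cdots\subset\rho^r=\nu[d]\quad\text{in }\cA,\qquad|\rho^a/\rho^{a-1}|=s_a,
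\]
whose $a$th step is a vertical strip if $m_a\leq k$, and a horizontal strip with $\rho^a_1-\rho^{a-1}_k\leq n-k$ if $m_a>k$.

If all $m_a\geq k$, then $K$ is the quantum Kostka number $K_{\nu/d/\mu,\lambda}$ with $\lambda=(s_1,\ldots,s_r)$. In this case the chains encode the dimer configurations of \cite{Korff} on a cylinder of circumference $n$ and height $r$. The residues $p_j(\rho^a)$ modulo $n$ give the binary string after row $a$, and $s_a$ is the number of horizontal dimers in that row.

\begin{Thm}[Curves and dimers]\label{thm:dimer}
Let $y_1,\ldots,y_r$ be nonzero real numbers such that the points $z_a=(-1)^{m_a-1}y_a^n$ are distinct. Consider the curves of degree $d$ with
\begin{equation}\label{problem}
\gamma(0)\in\overline{\Omega^\mu},\qquad\gamma(\infty)\in\overline{\Omega_\nu},\qquad\gamma(z_a)\in X_{m_a}(y_a),\quad1\leq a\leq r\,.
\end{equation}
\begin{enumerate}
\item[(i)] There are exactly $K$ such curves. Each is a transverse solution and is real. If all $y_a<0$, then each has all $\omega_\rho\geq0$.
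\item[(ii)] Fix the signs of the $y_a$ and let $|y_1|<\cdots<|y_r|$. Each solution continues uniquely over this region. As all ratios $y_a/y_{a+1}$ tend to zero, there is a unique chain in $\Gamma$ such that
\begin{equation}\label{limit}
D_\rho\,\omega_\rho\prod_{b>a}(-y_b)^{-s_b}\longrightarrow\delta_{\rho,\rho^a}\qquad\text{whenever }|\rho|=|\rho^a|\,.
\end{equation}
This is a bijection between the solutions and $\Gamma$.
\end{enumerate}
\end{Thm}

As an example take $k=2$, $n=4$, $d=1$ and $\mu=\nu=(1)$. Let
\[
w_\gamma=\prod_{j=1}^4(u+t_j)=u^4+w_1u^3+w_2u^2+w_3u+w_4
\]
and put $a_\rho=D_\rho\omega_\rho$. Then $a_{1}=w_4$, $a_{21}=w_2$ and $a_{32}=1$. By \eqref{Wr} and the Pl\"ucker relation, the remaining coordinates satisfy
\[
a_2+a_{11}=w_3,\quad2a_2a_{11}=w_2w_4,\qquad a_{31}+a_{22}=w_1,\quad2a_{31}a_{22}=w_2\,.
\]
The two discriminants are $w_4^2\sum t_j^{-2}$ and $\sum t_j^2$. So there are four real lines for all real $t_j\neq0$, in agreement with $\sigma_1^5=4q\sigma_1$.

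For constant curves and the ordinary Wronskian, Theorem \ref{thm:real}(i) corresponds to the conjecture of B. and M. Shapiro. That conjecture was proved by Eremenko and Gabrielov \cite{EG} for $k=2$ and by Mukhin, Tarasov and Varchenko \cite{MTV1,MTV2} in general. The latter authors also treated additive differences with imaginary step \cite{MTV3}. The classical counterpart of (ii) is due to Karp and Purbhoo \cite{KP}. In positive degree, Sottile \cite{Sottile} showed that \emph{some} choice of real conditions of codimension one has only real solutions. His argument takes osculating planes at widely separated points. The subspaces $E_m(y)$ are secant at conjugate points instead. They are torus translates of the cyclically symmetric points studied in \cite{Rietsch,Karp}, and with them no separation is needed.

\section{Transfer matrices at a root of unity}

Following the strategy of \cite{MTV2,KP}, we realise the coordinates $\omega_\rho$ as eigenvalues of self-adjoint operators. We work in the semisimple ribbon category of tilting modules of $U_\xi(\mathfrak{gl}_k)$ modulo negligible morphisms. Let $V$ be the vector representation and $c$ the braiding. We use the following known facts \cite{Andersen,BK,GW,Wenzl1,Wenzl2}.

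\begin{enumerate}
\item[(F1)] The simple summands of the tensor powers of $V$ are the objects $V_\rho$, $\rho\in\cA$. Tensoring with $V_{(s)}$, $s\leq n-k$, or with $V_{(1^s)}$, $s\leq k$, is multiplicity free and adds the strips allowed in the definition of $\Gamma$.
\item[(F2)] The braidings $c_i$ on $V^{\otimes L}$ satisfy $c_i-c_i^{-1}=\xi-\xi^{-1}$. The subobject of $V^{\otimes s}$ on which all $c_i=\xi$ is $V_{(s)}$, and the one on which all $c_i=-\xi^{-1}$ is $V_{(1^s)}$, for $s$ as in (F1).
\item[(F3)] The double braiding of $V_\rho\otimes V$ acts by $\zeta^{b-a}$ on the summand obtained by adding the box $(a,b)$. The quantum trace over $V_\kappa$ of the double braiding of $V_\kappa\otimes V_\rho$ is the scalar $\xi^{(1-k)|\kappa|}s_\kappa(\zeta^{p_1(\rho)},\ldots,\zeta^{p_k(\rho)})$.
\item[(F4)] Let $\pi_\rho$ be the projection of the first $|\rho|$ factors of $V^{\otimes L}$ onto their $V_\rho$-isotypic part. Each space $\Hom(V_\kappa,V^{\otimes L})$ has a positive definite Hermitian form for which the $c_i$ are unitary and the $\pi_\rho$ are self-adjoint.
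\end{enumerate}

For $J\subset\{1,\ldots,L\}$ let $b_J$ be the shortest positive braid which moves the strands in $J$ to the first $|J|$ positions. For $t\in\C^L$ define
\begin{equation}\label{beta}
\beta^\rho(t)=\sum_{|J|=|\rho|}\Bigl(\prod_{j\notin J}t_j\Bigr)\,b_J^{-1}\pi_\rho\,b_J\,.
\end{equation}
These are braided versions of the operators which Karp and Purbhoo \cite{KP} defined in the group algebra of the symmetric group. Since $\sum_{|\rho|=j}\pi_\rho=1$, we have
\begin{equation}\label{sum}
\sum_\rho\beta^\rho(t)\,u^{|\rho|}=\prod_{j=1}^L(u+t_j)\,.
\end{equation}

\begin{Thm}[An operator-valued curve]\label{thm:pluecker}
For fixed $t$ the operators $\beta^\rho(t)$ commute. The element $\boldsymbol\omega=\sum_\rho D_\rho^{-1}\beta^\rho(t)\,\bx_\rho$ satisfies the Pl\"ucker relations of $\Gr$ identically in $z$.
\end{Thm}

\begin{proof}
We first express $\boldsymbol\omega$ through transfer matrices. For $X=V_\kappa$ with $\kappa\in\Pi_{k,n}$ consider the Lax operator
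\[
t\,c_{V,X}^{-1}+u\,c_{X,V}:X\otimes V\to V\otimes X\,.
\]
Put $Q=V^{\otimes L}$. Let $\mathcal{L}_X(u):X\otimes Q\to Q\otimes X$ be the product of the Lax operators with parameters $t_1,\ldots,t_L$. Let $T_\kappa(u)$ be the quantum trace of $c_{Q,X}\mathcal{L}_X(u)$ over $X$.

Expand the product, and let $J$ be the set of factors in which $c_{X,V}$ is chosen. The strand $X$ passes on the same side of each strand outside $J$ on its way out and on its way back. These strands can therefore be pulled off to the right, which gives
\begin{equation}\label{expand}
c_{Q,X}\mathcal{L}_X(u)=\sum_Ju^{|J|}\Bigl(\prod_{j\notin J}t_j\Bigr)\,b_J^{-1}C_{|J|}\,b_J\,.
\end{equation}
Here $C_j$ is the double braiding of $X$ with the first $j$ factors of $Q$.

Put $x_p=\xi^{1-k+2p}u$ for $0\leq p<n$. Take the trace of \eqref{expand} using (F3), and apply \eqref{Wr} and the bialternant formula for $s_\kappa$. The result is
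\begin{equation}\label{minors}
\boldsymbol\omega(x_{p_1(\kappa)},\ldots,x_{p_k(\kappa)})=(2iu)^{\binom k2}\,\xi^{(k-1)|\kappa|}\,T_\kappa(u)\,.
\end{equation}
For $u\neq0$, evaluation at $x_0,\ldots,x_{n-1}$ is a change of basis of $\C^n$. The factor $\xi^{(k-1)|\kappa|}$ only rescales the basis vectors. So it suffices to show that all $T_\kappa(u)$ commute, and that for fixed $u$ they satisfy the Pl\"ucker relations.

Replace $\xi$ by a generic parameter $v$ and $V_\kappa$ by the Weyl module. The braiding preserves integral forms, so the entries of $T_\kappa(u)$ are Laurent polynomials in $v$. Identities for generic $v$ therefore specialise to $v=\xi$ and pass to the quotient category.

For generic $v$ the Lax operator, divided by $t$, defines Jimbo's evaluation module $V_\kappa(u)$ of the quantum loop algebra of $\mathfrak{gl}_k$ \cite{Jimbo}. Define $T_X$ in the same way for tensor products of these modules. Tracing over $X$ first and using naturality of $c_{Q,X'}$ gives $T_{X\otimes X'}=T_XT_{X'}$. Up to the normalising powers of the $t_j$, each entry of $T_X$ is the trace on $X$ of a series in the loop algebra which does not depend on $X$. Hence homogeneous relations among the $V_\kappa(u)$ in the Grothendieck ring hold for the $T_\kappa(u)$.

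The $q$-character of a module is the formal sum of the joint generalised eigenvalues of the principal quantum minors of orders $1,\ldots,k$. It is an injective ring homomorphism from the Grothendieck ring to a commutative ring \cite{FR,FM}. This proves commutativity.

On $V_\kappa(u)$ these minors are diagonal in the Gelfand--Tsetlin basis \cite{Cherednik,NT}. If the $m$th row of a pattern is $\kappa'$ and $p_j=\kappa'_j+k-j$, then the $m$th minor has eigenvalue
\[
v^{-\binom m2}\prod_{j=1}^m\bigl(v^{k-1-p_j}+v^{p_j+1-k}u/t\bigr)\,.
\]
So, up to a monomial independent of $\kappa$, the $q$-character is $\chi_k(p(\kappa))$, where $\chi_0=1$ and
\[
\chi_m(p_1,\ldots,p_m)=\prod_{j=1}^mg_{m,p_j}\sum_{p_j\geq p'_j>p_{j+1}}\chi_{m-1}(p'_1,\ldots,p'_{m-1})
\]
for certain commuting elements $g_{m,p}$. Suppose that $\chi_{m-1}(p')=\det(\phi_a(p'_j))$. Put $\Phi_a(p)=\sum_{0\leq p'\leq p}\phi_a(p')$ for $a<m$, and $\Phi_m=1$. Subtracting adjacent columns shows that $\chi_m(p)=\det(g_{m,p_j}\Phi_a(p_j))$. By induction the $\chi_k(p(\kappa))$ are the maximal minors of a $k\times n$ matrix. They therefore satisfy the Pl\"ucker relations.
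\end{proof}

The determinantal relations in this proof are a form of the formulae of Cherednik \cite{Cherednik} and Bazhanov and Reshetikhin \cite{BR}, whose paper also treats restricted models at roots of unity. Their interpretation as Pl\"ucker relations appears in \cite{KLWZ}. Transfer matrices inside Hecke algebras were studied by Isaev \cite{Isaev}.

\subsection{R-matrix and special Schubert conditions}

Put $\check R_i(t)=t_ic_i-t_{i+1}c_i^{-1}$, and let $t^{(i)}$ be $t$ with $t_i$ and $t_{i+1}$ exchanged. Given $m$ and $y\neq0$, let $s=|m-k|+1$, and let $\epsilon=1$ if $m\geq k$ and $\epsilon=-1$ otherwise. A \emph{string} of type $(m,y)$ is a block of $s$ consecutive sites with parameters
\[
-y\,\xi^{\epsilon(2j-1-s)},\qquad j=1,\ldots,s\,.
\]
Its \emph{projector} $P$ is the Hecke symmetriser or antisymmetriser on the block. Thus $c_iP=Pc_i=\epsilon\xi^\epsilon P$ for the $c_i$ inside the block, and $P$ is self-adjoint. The $j$th elementary symmetric function of the parameters of a string is $(-y)^j\qb sj$, where
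\[
\qb sj=\prod_{l=1}^j\frac{\sin(\pi(s+1-l)/n)}{\sin(\pi l/n)}>0\,.
\]

\begin{Prop}\label{prop:string}
\begin{enumerate}
\item[(i)] $\check R_i(t)\beta^\rho(t)=\beta^\rho(t^{(i)})\check R_i(t)$.
\item[(ii)] Let $t$ consist of some zeros followed by strings of types $(m_a,y_a)$, and let $P$ be the product of their projectors. The image of $P$ is invariant under all $\beta^\rho(t)$. On this image they are self-adjoint if all $y_a$ are real, and positive semidefinite if all $y_a<0$.
\item[(iii)] Let $\omega$ be the value of $\boldsymbol\omega$ on a joint eigenvector in the image of $P$. Then at $z=z_a$ the vector $\omega$ is zero or represents a point of $X_{m_a}(y_a)$.
\end{enumerate}
\end{Prop}

\begin{proof}
(i) A term of \eqref{beta} commutes with $c_i$ if $J$ contains both or neither of $i,i+1$, and then its coefficient is symmetric in $t_i,t_{i+1}$. The other terms come in pairs $t_{i+1}A+t_ic_i^{-1}Ac_i$. For any $A$, the relation in (F2) gives
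\[
\check R_i(t)\,(t_{i+1}A+t_ic_i^{-1}Ac_i)=(t_iA+t_{i+1}c_i^{-1}Ac_i)\,\check R_i(t)\,.
\]

(ii) Inside a string $t_{i+1}=\zeta^\epsilon t_i$. As $n\geq3$, the kernel of $\check R_i(t)$ is the eigenspace $c_i=\epsilon\xi^\epsilon$. It is invariant by (i), so $\beta^\rho P=P\beta^\rho P$. Since $Pc_i^{-1}Ac_iP=PAP$, the positive semidefinite operator $Pb_J^{-1}\pi_\rho b_JP$ depends only on the numbers $j_a$ of elements of $J$ in each string. Its total coefficient in $P\beta^\rho P$ is $\prod_a(-y_a)^{s_a-j_a}\qb{s_a}{j_a}$. This proves (ii).

(iii) Consider a single string of type $(m,y)$, so that $Q=V^{\otimes s}$, and let $X=V_\kappa$. The arguments for (i) and (ii) apply unchanged to \eqref{expand}. They give
\[
c_{Q,X}\mathcal{L}_X(u)P=\sum_{j=0}^su^j(-y)^{s-j}\qb sj\,PC_jP\,.
\]
Let $Y_l$ be the double braiding of $X\otimes V^{\otimes(l-1)}$ with the next factor $V$. The $Y_l$ commute and $Y_{l+1}=c_lY_lc_l$. Moreover $Y_1\cdots Y_j$ is $C_j$ times the full twist braid on the first $j$ factors of $Q$. Hence
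\[
P\prod_{l\in J}Y_l\;P=\zeta^{\epsilon\sum_{l\in J}(l-1)}\,PC_{|J|}P\,.
\]
Symmetric functions of the $Y_l$ commute with $P$, so summing over $J$ yields
\begin{equation}\label{factor}
c_{Q,X}\mathcal{L}_X(u)P=\prod_{l=1}^s\bigl(\xi^{\epsilon(1-s)}u\,Y_l-y\bigr)P\,.
\end{equation}
By (F3), on a summand $V_{\kappa^+}$ this product is computed by replacing the $Y_l$ with the numbers $\zeta^{b-a}$, $(a,b)\in\kappa^+/\kappa$.

If $\epsilon=1$ and $\kappa_1<s$, every horizontal strip $\kappa^+/\kappa$ of size $s$ contains the box $(1,s)$. If $\epsilon=-1$ and $\kappa_s=0$, every vertical strip of size $s$ contains the box $(s,1)$. In both cases \eqref{factor} vanishes at $u=\xi^{k-m}y$. For these $\kappa$ it follows that $T_\kappa(\xi^{k-m}y)P=0$ on any chain of sites containing the string.

At this value of $u$ the points $x_0,\ldots,x_{m-1}$ in \eqref{minors} are the points defining $E_m(y)$. The condition on $\kappa$ says that $\{p_j(\kappa)\}$ is contained in $\{0,\ldots,m-1\}$ in the first case, and contains this set in the second. The vanishing of all these minors defines $X_m(y)$.
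\end{proof}

\section{Quantum cohomology and the Wronski map}

Let $\cU\subset\C^N$ be the open set of monic polynomials $w$ of degree $N$ which satisfy $w(0)\neq0$ and have no factor of the form $u^n-a$. Write $\cM_\cU$ for its preimage in $\cM$. Let $\Lambda$ be the span of $\bx_\mu$, $\bx_{\nu[d]}$ and the $\bx_\rho$ with $|\mu|<|\rho|<|\nu[d]|$. Let $Z\subset\Lambda$ be the reduced variety of those $\omega$ which are decomposable for every $z$ and have $D_{\nu[d]}\omega_{\nu[d]}=1$. We assume $N\geq1$. For $N=0$ the next proof shows that $\cM$ is empty or consists of one constant coordinate subspace.

\begin{Prop}\label{prop:finite}
\begin{enumerate}
\item[(i)] The Wronskian of a curve in $\cM$ has order $|\mu|$ at zero and degree $|\nu[d]|$.
\item[(ii)] The map $Z\to\C^N$, $\omega\mapsto u^{-|\mu|}\Wr_\omega$, is finite. The preimage of $\cU$ is $\cM_\cU$, which is smooth of pure dimension $N$ and flat over $\cU$.
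\item[(iii)] The solutions of \eqref{problem} form a finite subscheme of $\cM_\cU$ of length $K$.
\end{enumerate}
\end{Prop}

\begin{proof}
(i) Near $z=0$ write $\omega=f_1\wedge\cdots\wedge f_k$, where the $f_j\in\C[[x]]$ lift a basis of $\gamma(0)$. Since $p_j(\mu)<n$, we can choose $f_j$ of order exactly $p_j(\mu)$ in $x$. So $\omega_\mu\neq0$, and all other terms of $\omega$ have $|\rho|>|\mu|$. The same argument for $z^{-d}\omega$ at infinity shows that $\omega_{\nu[d]}\neq0$, and that all other terms have $|\rho|<|\nu[d]|$.

(ii) A nonzero decomposable $\omega$ is a polynomial $g(z)$ times the Pl\"ucker vector $\omega'$ of a curve. By (i),
\[
\Wr_\omega(u)=g((-1)^{k-1}u^n)\,\Wr_{\omega'}(u)\neq0\,.
\]
Thus the linear projection $\Wr$ has no base point on the decomposable locus in $\mathbb{P}(\Lambda)$, and is finite there. Restricting to the affine chart of monic polynomials gives the first claim.

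If $\omega\in Z$ maps into $\cU$, then $g$ has no nonzero root. Also $\omega_\mu\neq0$, so $g(0)\neq0$. Hence $g$ is constant, and $\omega\in\cM_\cU$ by (i).

The space of all curves of degree $d$ is smooth of dimension $nd+k(n-k)$, and the Pl\"ucker vector embeds it in a projective space. The cells $\Omega^\mu$ and $\Omega_\nu$ are orbits of opposite Borel subgroups, whose Lie algebras span $\mathfrak{gl}_n$. So the $GL_n$-equivariant map $\gamma\mapsto(\gamma(0),\gamma(\infty))$ is transverse to $\Omega^\mu\times\Omega_\nu$. Therefore $\cM$ is smooth of pure dimension $N$. A finite map between smooth varieties of equal dimension is flat.

(iii) Extend the conditions \eqref{problem} as degeneracy loci to the Quot scheme of subsheaves of $\mathcal{O}^n_{\mathbb{P}^1}$ of rank $k$ and degree $-d$. Bertram \cite{Bertram} proved that these loci have the expected codimensions and that their intersection number is $K$.

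Let $\omega\neq0$ be the determinant of a subsheaf in their intersection. The argument for (i), with inequalities for the orders, shows that $\omega\in\Lambda$. By \eqref{Wr}, the condition at $z_a$ forces $\Wr_\omega$ to vanish at the $s_a$ points $y_a\xi^{s_a+1-2j}$, $1\leq j\leq s_a$. These satisfy $u^n=(-1)^{k-1}z_a$. The $z_a$ are distinct and $s_a<n$. So we have found $N$ distinct nonzero roots, and they include no full orbit under multiplication by $\zeta$.

It follows that a multiple of $\omega$ lies in the fibre of $Z$ over one fixed polynomial in $\cU$. By (ii) the intersection is finite and lies in $\cM_\cU$. The degeneracy loci are Cohen--Macaulay, so its length is the intersection number.
\end{proof}

From now on $L=|\nu[d]|$ and the first $|\mu|$ parameters are zero. We rename the remaining ones $t=(t_1,\ldots,t_N)$ and put $w_t(u)=\prod_j(u+t_j)$. Only sets $J$ containing the first $|\mu|$ sites contribute to \eqref{beta}. The $\beta^\rho(t)$ therefore commute with all endomorphisms of $V^{\otimes|\mu|}$. After choosing a summand $V_\mu$ of this object, they act on the Hilbert space
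\[
\cH=\Hom(V_{\nu[d]},V_\mu\otimes V^{\otimes N})\,.
\]

\begin{Thm}[Completeness of the spectrum]\label{thm:spectrum}
Suppose that $w_t\in\cU$ and that equal entries of $t$ are consecutive. Let $B_t$ be the coordinate ring of the scheme-theoretic fibre of $\cM$ over $w_t$. Then $\omega_\rho\mapsto D_\rho^{-1}\beta^\rho(t)$ makes $\cH$ a free $B_t$-module of rank one.
\end{Thm}

\begin{proof}
We first treat generic parameters. Let all ratios $t_j/t_{j+1}$ tend to zero. For $|\rho|=|\mu|+j$ the dominant term of \eqref{beta} is the one in which $J$ is an initial segment, so
\begin{equation}\label{GT}
(t_{j+1}\cdots t_N)^{-1}\beta^\rho(t)\longrightarrow\pi_\rho\,.
\end{equation}
The joint eigenspaces of the $\pi_\rho$ on $\cH$ are lines, indexed by the saturated chains from $\mu$ to $\nu[d]$ in $\cA$. Hence the $\beta^\rho(t)$ have $\dim\cH$ distinct joint eigenvalues for generic $t$.

On $\cH$ we have $\beta^{\nu[d]}=1$, and $\beta^\rho=0$ unless $\bx_\rho\in\Lambda$. By Theorem \ref{thm:pluecker} and \eqref{sum}, each joint eigenvalue is a point of $Z$ over $w_t$. So every polynomial vanishing on $Z$ vanishes on the operators $D_\rho^{-1}\beta^\rho(t)$ for generic $t$, and hence for all $t$. Moreover $\cM_\cU\to\cU$ has degree $\dim\cH$. This follows from (F1) and Proposition \ref{prop:finite}(iii) with all $m_a=k$.

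Now fix $t$ as in the theorem. Let $S$ be the completed local ring of $\C^N$ at $t$, and let $G$ be the stabiliser of $t$ in the symmetric group. Then $S^G$ is the completed local ring of $\cU$ at $w_t$. The group $G$ is generated by adjacent transpositions $(i,i+1)$. For these, the operators
\[
\check R_i/(\xi t_i-\xi^{-1}t_{i+1})
\]
are regular at $t$ and equal to the identity there. They satisfy the Yang--Baxter equation and the inversion relation. Composed with the exchange of variables, they define a semilinear action of $G$ on $\cH\otimes S$. This action commutes with the $\beta^\rho$ by Proposition \ref{prop:string}(i), and it is trivial on the closed fibre.

Averaging a basis of $\cH$ over $G$ thus gives an invariant basis of $\cH\otimes S$. So $F=(\cH\otimes S)^G$ is free over $S^G$, with closed fibre $\cH$. It is a module over $B=\C[Z]\otimes_{\C[\C^N]}S^G$. By Proposition \ref{prop:finite}(ii), $B$ is a finite product of regular local rings of dimension $N$. Since $F$ has depth $N$, the Auslander--Buchsbaum formula shows that it is free over each factor.

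Each of the ranks is at most one, because the generic spectrum is simple. Both $F$ and $B$ have rank $\dim\cH$ over $S^G$, so each rank is exactly one. Hence $F\cong B$, and on the closed fibre $\cH\cong B_t$.
\end{proof}

\subsection{Reality and the bijection with dimers}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Write $w_\gamma=w_t$ with $t_1\leq\cdots\leq t_N$ real. Since $n\geq3$, the polynomial $u^n-a$ has a nonreal zero for every $a\neq0$. So $w_t\in\cU$ and Theorem \ref{thm:spectrum} applies.

By (F4), each $\beta^\rho(t)$ is a real linear combination of orthogonal projections. The algebra $B_t$ is thus generated by commuting self-adjoint operators. It is therefore reduced, and all its points have real coordinates. This proves (i) and (iii). If all $t_j>0$, the $\beta^\rho(t)$ are positive semidefinite, which proves (ii).
\end{proof}

In particular, the transfer matrices have simple joint spectrum on $\cH$ even for the homogeneous chain $t=(1,\ldots,1)$.

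\begin{proof}[Proof of Theorem \ref{thm:dimer}]
(i) Let $t$ consist of the strings of types $(m_1,y_1),\ldots,(m_r,y_r)$. As in the proof of Proposition \ref{prop:finite}(iii), its entries are distinct and $w_t\in\cU$. So $\cH\cong B_t$ by Theorem \ref{thm:spectrum}. The fibre is cut out by $N$ equations in a smooth variety of dimension $N$. Hence each local factor of $B_t$ is Gorenstein and has a one-dimensional socle. In other words, every joint eigenspace of the $\beta^\rho(t)$ on $\cH$ is a line.

Let $P$ be the product of the projectors of the strings. By (F1) and (F2), $\dim P\cH=K$. By Proposition \ref{prop:string}(ii), the $\beta^\rho(t)$ are simultaneously diagonalisable on $P\cH$. Their eigenvalues are real, and nonnegative if all $y_a<0$. As the joint eigenspaces are lines, we obtain $K$ distinct real curves in $\cM$.

These curves solve \eqref{problem} by Proposition \ref{prop:string}(iii). The solution scheme has length $K$ by Proposition \ref{prop:finite}(iii). So there are no other solutions, and all are transverse.

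(ii) The solutions are the simple joint eigenvalues of a continuous family of commuting self-adjoint operators on the fixed space $P\cH$. They therefore form a covering of the region. The region is convex, so the covering is trivial.

The product of the parameters in string $b$ is $(-y_b)^{s_b}$. As in \eqref{GT}, for $|\rho|=|\mu|+s_1+\cdots+s_a$ the operator $\beta^\rho\prod_{b>a}(-y_b)^{-s_b}$ tends to $\pi_\rho$. By (F1), the joint eigenspaces of these projections on $P\cH$ are lines indexed by $\Gamma$. The part of the region where all ratios are smaller than a given bound is connected. So each sheet converges to exactly one of these lines, and different sheets converge to different lines. This gives \eqref{limit} and the bijection.
\end{proof}

To recover the classical theorems, fix $l$ and regard the $k$-dimensional spaces of polynomials of degree less than $l$ as constant curves, for $n\geq l$. As $n\to\infty$, the ratio $D_\rho/D_\emptyset$ tends to a constant multiple of $\prod_{a<b}(p_a-p_b)$. So \eqref{Wr} tends, up to scale, to the ordinary Wronskian. The ordinary Wronski map is finite, and isolated solutions persist under perturbation of a linear section. Hence a space whose ordinary Wronskian is $W$ is a limit of spaces whose Wronskian \eqref{Wr} is $W$. If $W$ has only real zeros, Theorem \ref{thm:real} shows that the space is real \cite{MTV1}. If in addition no zero is positive, the space is totally nonnegative \cite{KP}.

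Two natural extensions are not proved here. First, Theorem \ref{thm:dimer} allows arbitrary Schubert conditions only at $0$ and $\infty$. We expect it to hold with rectangular conditions at the other points, corresponding to general Kirillov--Reshetikhin modules. Second, the bijection of \cite{Korff} labels our curves by crystal vertices. We expect that moving two points $y_a$ of the same sign past each other acts on these labels by the combinatorial $R$-matrix.

\end{document}
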